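# The Baum–Connes conjecture for relatively hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a countable group, hyperbolic relative to finitely many subgroups $P_i$. We prove that, for every coefficient algebra, the obstruction to the Baum–Connes conjecture for $G$ is the direct sum of the obstructions for the $P_i$. Hence $G$ satisfies the conjecture, with or without coefficients, if and only if all the $P_i$ do. The strong Novikov conjecture also passes from the $P_i$ to $G$. Nothing is assumed about the $P_i$.

## 1. Introduction

For a countable group $G$ and a separable $G$-C\*-algebra $A$, let
$$\mu_{G,A}\colon K^{\rm top}_*(G,A)\to K_*(A\rtimes_rG)$$
be the assembly map. The Baum–Connes conjecture says that $\mu_{G,\mathbb C}$ is bijective. The conjecture with coefficients says this for every $A$.

Let $G$ be hyperbolic relative to finitely many subgroups $P_i$. Fukaya and Oguni [FO] proved the *coarse* Baum–Connes conjecture for $G$ when each $P_i$ satisfies it and has a finite universal space for proper actions. The underlying question is whether the Baum–Connes conjecture itself passes from the $P_i$ to $G$. Bartels [Ba] settled the analogous question for the Farrell–Jones conjecture. For Baum–Connes, the best previous results are the following.

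* Lafforgue [La] proved the conjecture with coefficients for hyperbolic groups. Free products are covered by work of Pimsner [Pi] and Oyono-Oyono [Oy].
* Nishikawa and Petrosyan [NP] proved it when each $P_i$ is residually finite and all its wreath products with finite groups satisfy it. They use Dehn filling and Lafforgue's theorem. Wang, Wang, Zhang and Zhou [WWZZ] treated a localized version of the conjecture, again for residually finite $P_i$.
* Lajoinie-Dodel [LD] proved the conjecture without coefficients for a class of peripheral subgroups that includes CAT(0) groups with rapid decay.
* Deng and Toyota [DT] proved that a twisted coarse conjecture holds for $G$ if and only if it holds for the $P_i$.

We answer the question in general. The conjecture with coefficients can fail [HLS], and counterexamples without coefficients have been announced [OAI]. We therefore state our result as a formula for the obstruction.

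By Meyer and Nest [MN] there is a separable $G$-C\*-algebra $\mathsf N$, the cone of the Dirac morphism, with the following property. For $H\le G$ and any separable $H$-C\*-algebra $A$, the groups $\operatorname{Obs}_*(H,A)=K_*((A\otimes\mathsf N)\rtimes_rH)$ fit into a natural long exact sequence
$$\cdots\to K_*^{\rm top}(H,A)\xrightarrow{\mu_{H,A}}K_*(A\rtimes_rH)\to\operatorname{Obs}_*(H,A)\to K^{\rm top}_{*-1}(H,A)\to\cdots.\tag{1.1}$$
All tensor products of C\*-algebras are minimal.

**Theorem A.** *Let $G$ be a countable group, hyperbolic relative to finitely many subgroups $P_i$. For every separable $G$-C\*-algebra $A$, the inclusions induce an isomorphism*
$$\bigoplus_i\operatorname{Obs}_*(P_i,A)\ \cong\ \operatorname{Obs}_*(G,A).$$

**Corollary B.**

1. *The map $\mu_{G,A}$ is bijective if and only if every $\mu_{P_i,A}$ is. In particular, $G$ satisfies the Baum–Connes conjecture if and only if every $P_i$ does.*
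2. *The group $G$ satisfies the conjecture with coefficients if and only if every $P_i$ does.*
3. *If every $\mu_{P_i,A}$ is injective, or rationally injective, then so is $\mu_{G,A}$.*

For example, by [HK], every group hyperbolic relative to amenable or a-T-menable subgroups satisfies the conjecture with coefficients. We do not use Lafforgue's theorem, so the case without peripheral subgroups gives a new proof of it.

Let $\mathcal F$ be the family of subgroups of $G$ that are virtually cyclic or conjugate into some $P_i$. Theorem A follows from a vanishing theorem.

**Theorem C.** *Suppose that $G$ is finitely generated. If $K_*((A\otimes C_0(O))\rtimes_rH)=0$ for all $H\in\mathcal F$ and all second countable locally compact $H$-spaces $O$, then $K_*(A\rtimes_rG)=0$.*

**Method.** Bartels's theorem gives vanishing after tensoring $A$ with the functions on a compactification of $G$ (§6). The difficulty is to remove these functions. As in [BLR], this requires a transfer. Following [La], we build it by conjugating the differential of a Rips complex by $e^{t\rho}$, where $\rho$ is a smoothed distance.

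Lafforgue controls this deformation by constructing Hilbert norms on which the group acts with small exponential growth. We construct no such norms. We truncate the inverse of a given invertible element at length $r$, with exponentially small error. The resulting matrices have size $e^{O(r)}$, so their spectral radii are controlled by a *fixed* power. The entries of that power are given by multilinear Schur multipliers in a fixed number of variables. We bound these by $e^{o(r)}$ by counting the equality tests needed to compute them (§§3–4). A triangular conjugation then handles the vertices of infinite valence (§5).

Our smoothed distance adapts ideas of [MY] and [CD]. Schur multiplier estimates on hyperbolic groups go back to [Oz]. The triangular conjugation is modelled on [PS], and §6 is in the spirit of [KS] and [GWY].

## 2. Geometry

Until §7, $G$ is infinite, $\Sigma$ is a finite symmetric generating set, and the $P_i$ are infinite. Let $\ell$ be the left-invariant word metric. The letter $C$ denotes constants depending only on fixed data, and $C_g$ may also depend on $g$. "Large" means larger than a suitable such constant.

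### 2.1. Angles and slices

Put $\mathcal C=\bigsqcup_iG/P_i$ and $X=G\sqcup\mathcal C$. The letters $c,c'$ always denote *cone vertices*, that is, elements of $\mathcal C$. Let $\Gamma$ be the Cayley graph together with an edge from each coset to each of its elements. All edges have length one, and every edge has an endpoint in $G$. Write $d$ for the metric of $\Gamma$ and $(y|y')_x$ for the Gromov product.

The graph $\Gamma$ is hyperbolic, it has finitely many $G$-orbits of circuits of each length, and two distinct vertices have finite common stabilizer [Bo, Hr].

Let $I(x,v)$ be the set of vertices on geodesics from $x$ to $v$. The *slice* $I_n(x,v)$ consists of those at distance $n$ from $x$. For $n>d(x,v)$ put $I_n(x,v)=\{v\}$.

For $g\in G$, let $N_L(g)$ consist of the elements $g'$ with $\ell(g,g')\le L$ and the cosets containing them. This is a finite set, equal to $gN_L(1)$. For $E\subset X$ put $N_L(E)=\bigcup_{g\in E\cap G}N_L(g)$.

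For $y\ne c$, let $\operatorname{pr}_c(y)=I_1(c,y)\subset G$. For $y,y'\neq c$ define
$$\angle_c(y,y')=\operatorname{diam}_\ell\big(\operatorname{pr}_c(y)\cup\operatorname{pr}_c(y')\big).$$
The next two lemmas are standard. We include short proofs.

**Lemma 2.1.** *There is $L_0\ge1$ such that $\angle_c(y,y')\le L_0$ whenever some geodesic from $y$ to $y'$, possibly constant, avoids $c$.*

*Proof.* Complete this geodesic to a $\delta$-slim triangle with vertex $c$. On each side issuing from $c$, take the vertex at distance $2\delta+1$ from $c$, or the endpoint if the side is shorter. It is joined to one of the other sides by a path of length at most $\delta$ avoiding $c$. Hence the two neighbours of $c$ in the triangle are joined by a path of bounded length avoiding $c$. They therefore coincide or lie on a circuit of bounded length. ∎

We use the following consequences without further comment.

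* Angles satisfy the triangle inequality, and $\angle_c(g,y)\le(L+1)L_0$ for $y\in N_L(g)\setminus\{c\}$.
* If $w\in I(y,c)\setminus\{c\}$, then $\angle_c(y,w)\le L_0$. If $w\in I(y,y')$ and $c\notin\{y,w,y'\}$, then $\angle_c(y,w)\le L_0$ or $\angle_c(w,y')\le L_0$.
* If $\angle_c(y,y')>L_0$, then $c$ *separates* $y$ from $y'$: every geodesic between them passes through $c$. If also $y\in\mathcal C$, then $\operatorname{pr}_y(y')=\operatorname{pr}_y(c)$.

Adding up along a geodesic gives, for $g\in G$ and $L\ge1$,
$$\angle_c(g,y)\le L\ \text{ for all }c\ne y\quad\Longrightarrow\quad y\in N_{Ld(g,y)}(g).\tag{2.1}$$

**Lemma 2.2.** *There is $\nu$ such that (a) and (b) hold.*

*(a) Every vertex in $G$ on one side of a geodesic triangle lies in $N_\nu$ of the union of the other two sides.*

*(b) If $1\le n\le(v|v')_x$, then*
$$I_{n-1}(x,v)\cup I_n(x,v)\cup I_{n-1}(x,v')\cup I_n(x,v')\subset N_\nu(g)$$
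*for every $g\in G$ in this union.*

*(c) If $v,v'\in N_L(g_0)$, the inclusion in (b) holds for all $n\ge1$, with $\nu$ replaced by a constant depending on $L$.*

*Proof.* (a) Let $z$ be the vertex. Take a shortest path from $z$ to the other two sides, ending at $w$. Its length is at most $\delta$. An interior cone vertex $c$ of this path misses the other two sides, and it misses one of the halves into which $z$ divides its side. So $\angle_c(z,w)\le3L_0$. Thus the last element of $G$ on the path is at bounded word distance from $z$. This suffices if $w\in G$.

If $w\in\mathcal C$, start at $z$, follow a half that misses $w$, and continue along the other sides up to the vertex $p$ just before $w$. Then $\angle_w(z,p)\le3L_0$, so $\ell(z,p)$ is bounded.

(b), (c) Let $g\in G$ come from the slices for $v$, and let $y$ come from those for $v'$. The case $v=v'$ is allowed. Hyperbolicity bounds $d(g,y)$. Let $c\ne y$. If $d(x,c)\ge n$, geodesics from $x$ to $g$ and to $y$ avoid $c$. If $d(x,c)<n$, geodesics from $g$ to $v$ and from $y$ to $v'$ avoid $c$, and either hypothesis bounds $\angle_c(v,v')$. So $\angle_c(g,y)$ is bounded in both cases. Apply (2.1). ∎

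In particular, for fixed $L$, the set $N_L(I(x,v))$ has boundedly many vertices at each distance from $x$, and likewise from $v$.

### 2.2. A random walk towards a vertex

For $1\le n\le d(z,y)$ put
$$S_n(z,y)=\{w\in N_\nu(I_{n-1}(z,y)\cup I_n(z,y)):d(z,w)=n\}.$$
Define $S_n^+(z,y)$ in the same way with $2\nu$ in place of $\nu$. These sets have bounded size, and $(w|y)_z\ge n-\nu-1$ for $w\in S_n^+(z,y)$. By Lemma 2.2(b),
$$I_n(z,y)\subset S_n(z,w)\subset S_n^+(z,y)\qquad\text{if }1\le n\le(w|y)_z.\tag{2.2}$$

Fix a large integer $D$, and define a probability measure $\omega_z(y)$ on $X$ as follows. If $d(z,y)<D$, it is $\delta_y$. Otherwise let $k=\lfloor d(z,y)/D\rfloor$. Choose $y_k$ uniformly in $S_{kD}(z,y)$. Then choose $y_j$ uniformly in $S_{jD}(z,y_{j+1})$ for $j=k-1,\dots,1$. Let $\omega_z(y)$ be the law of $y_1$.

By (2.2), we may use the sets $S_{jD}^+(z,y)$ as state spaces, and each transition matrix has a column whose entries are uniformly bounded below. So there is $\varepsilon\in(0,1)$ such that
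$$\text{any two rows of a product of $j$ consecutive transition matrices differ by at most }2e^{-\varepsilon Dj}\text{ in }\ell^1.\tag{2.3}$$

**Lemma 2.3.**

*(a) $\|\omega_z(y)-\omega_z(y')\|_1\le Ce^{-\varepsilon(y|y')_z}$.*

*(b) If $w\in\operatorname{supp}\omega_z(y)$ and $w\ne y$, then geodesics from $w$ to $y$ stay more than $4\nu$ away from $z$.*

*(c) Suppose $\angle_c(z,y)$ is large. If $d(z,c)\ge D$, then $\omega_z(y)=\omega_z(c)$. If $d(z,c)<D$, then every $w\in\operatorname{supp}\omega_z(y)$ satisfies $w\ne c$ and $\angle_c(w,y)\le C$.*

*Proof.* (a) Suppose $j\ge1$ and $(j+1)D\le(y|y')_z$. By hyperbolicity and (2.2), the walk from $y'$ lies in $S^+_{jD}(z,y)$ at level $jD$. From there on, the two walks use the same matrices. Apply (2.3).

(b) We have $(w|y)_z\ge D-\nu-1>4\nu$.

(c) Let $n>d(z,c)$ and $w\in S_n^+(z,y)$. Then $w\ne c$ and $w\in N_{2\nu}(I(c,y))$, so $\angle_c(w,y)\le C$. This proves the second assertion. It also shows that $c$ separates $z$ from $w$. Hence, at the first level $n'\le d(z,c)$ that it visits, the walk from $y$ is uniform on $S_{n'}(z,c)$. This is how the walk from $c$ starts. ∎

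### 2.3. A smoothed distance

For $z\in G$, let $\Phi_z(y,y')$ be $1$ if $z\in N_{2\nu}(I(y,y'))$ and $0$ otherwise. Extend $\Phi_z$ bilinearly to measures. For $x,v\in X$ put
$$\varphi_z(x,v)=\Phi_z(\omega_z(x),\omega_z(v)),\qquad\rho(x,v)=\sum_{z\in G}\varphi_z(x,v).$$
The function $\rho$ is symmetric and $G$-invariant.

**Lemma 2.4.**

*(a) $\varphi_z(x,v)=1$ if $z\in I(x,v)$, and $\varphi_z(x,v)=0$ if $z\notin N_{4\nu}(I(x,v))$. Hence $d/2\le\rho\le C(d+1)$ and $\rho(c,c)=0$.*

*(b) If $y$ is at bounded $d$-distance from $I(x,v)$, then $\rho(x,y)-\rho(x,v)\le C-d(y,v)/2$.*

*(c) There is $L_1\ge L_0$ such that $\rho(x,v)=\rho(x,c)+\rho(c,v)$ whenever $\angle_c(x,v)>L_1$.*

*(d) If $d(x,x')$ and $d(v,v')$ are bounded, then the double difference*
$$\rho(x,v)-\rho(x',v)-\rho(x,v')+\rho(x',v')=\sum_z\Phi_z\big(\omega_z(x)-\omega_z(x'),\,\omega_z(v)-\omega_z(v')\big)\tag{2.4}$$
*tends to $0$ uniformly as $d(x,v)\to\infty$.*

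*Proof.* (a) Take $y\in\operatorname{supp}\omega_z(x)$ and $y'\in\operatorname{supp}\omega_z(v)$. Consider any geodesic quadrilateral with corners $x,y,y',v$. By Lemma 2.2(a), each vertex in $G$ on one side lies in $N_{2\nu}$ of the other three. By Lemma 2.3(b), each of the sides $[x,y]$ and $[y',v]$ is constant or stays more than $4\nu$ away from $z$. Both claims about $\varphi_z$ follow.

(b) For $z\in N_{4\nu}(I(x,y))$ we have $(v|y)_z\ge d(z,y)-C$. By Lemma 2.3(a), the sum of $|\varphi_z(x,v)-\varphi_z(x,y)|$ over these $z$ is bounded. The other $z$ contribute nothing to $\rho(x,y)$, and at least $d(y,v)/2-C$ of them lie in $I(x,v)$.

(c) The elements $z\in G$ of $N_{4\nu}(I(x,c))$ satisfy $\angle_c(z,x)\le C$. Those of $N_{4\nu}(I(c,v))$ satisfy $\angle_c(z,v)\le C$. So, for large $L_1$, these two sets partition $G\cap N_{4\nu}(I(x,v))$. By symmetry it suffices to show that $\varphi_z(x,v)=\varphi_z(x,c)$ for $z$ in the first set.

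If $d(z,c)\ge D$, this follows from Lemma 2.3(c). Otherwise $\omega_z(c)=\delta_c$. Take $y,y'$ as in (a). Then $\angle_c(y',v)\le C$ by Lemma 2.3(c). Since $y\in N_{2\nu}(I(z,x))$, either $y=c$ or $\angle_c(y,x)\le C$. Hence $I(y,y')=I(y,c)\cup I(c,y')$ and $z\notin N_{2\nu}(I(c,y'))$. So $\Phi_z(y,y')=\Phi_z(y,c)$.

(d) There are at most $C(d(x,v)+1)$ nonzero terms, and $(x|x')_z+(v|v')_z\ge d(x,v)-C$. Apply Lemma 2.3(a). ∎

### 2.4. The chain complex

By [MP, Theorem 1.1] there is a contractible $G$-invariant simplicial complex with vertex set $X$ and finitely many orbits of simplices, namely a relative Rips complex. Let $\mathcal S$ be its set of simplices, including $\emptyset$. Let $V=\bigoplus_{k\ge-1}V_k$ be its augmented oriented chain complex over $\mathbb C$. It is an exact subcomplex of the exterior algebra $\bigwedge\mathbb C[X]$.

After choosing orientations, $\mathcal S$ is a basis of $V$, and $G$ acts by signed permutation matrices $\pi(g)$. For an operator $M$ on $V$, write $M^g=\pi(g)M\pi(g)^{-1}$.

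There is an equivariant chain map $\Pi\colon\bigwedge\mathbb C[X]\to V$ that is the identity on $V$. To construct it by induction on dimension, choose a filling for each new orbit of simplices and average it, with signs, over the finite stabilizer.

Let $s_nv\in\mathbb C[X]$ be the uniform probability measure on $I_n(1,v)$. Let $h(\emptyset)$ be the vertex $1$, and put
$$h(v_0\wedge\dots\wedge v_k)=\sum_{n\ge1}\Pi\operatorname{Alt}\sum_{i=0}^k(-1)^i\,s_{n-1}v_0\wedge\dots\wedge s_{n-1}v_i\wedge s_nv_i\wedge\dots\wedge s_nv_k.\tag{2.5}$$
Here $\operatorname{Alt}$ is the signed average over orderings of the $v_i$. The usual prism identity gives $\partial h+h\partial=1$.

The $n$-th term of (2.5) vanishes unless $d(1,v_i)\ge n$ for some $i$. In that case choose $g\in G$ in $I_{n-1}(1,v_i)\cup I_n(1,v_i)$. By Lemma 2.2(c), all slices in the term lie in $N_C(g)$. So the term is a combination, with bounded coefficients, of simplices contained in $N_{C'}(g)$.

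Let $\rho(x,\sigma)$ be the mean of $\rho(x,v)$ over $v\in\sigma$, and put $\rho(x,\emptyset)=0$. Let $e^{t\rho}$ be the diagonal operator with entries $e^{t\rho(1,\sigma)}$. For $t\ge0$ write
$$M_t=e^{t\rho}Me^{-t\rho}.$$

Finally, we attach an *anchor* $a(\sigma)\in G$ to each simplex. Put $a(\emptyset)=1$ and $a(g)=g$, and choose $a(c)\in\operatorname{pr}_c(1)$. In positive dimension, choose $a(\sigma)$ so that $a(\sigma)^{-1}\sigma$ belongs to a fixed finite set of orbit representatives.

Then $\sigma\subset N_C(a(\sigma))$, so the fibres of $a$ have bounded size. If a nonempty simplex $\sigma\subset N_L(g)$ is not a cone vertex, then $\ell(g,a(\sigma))$ is bounded in terms of $L$, because the stabilizer of $\sigma$ is finite.

**Lemma 2.5.**

*(a) Let $v\in\sigma$ and $g\in G\cap I(1,v)$. Suppose that $L=\angle_c(g,a(\sigma))$ is large. Then $c$ lies on every geodesic from $g$ to $v$, and $\sigma\ne\{c\}$. Moreover, $\angle_c(1,a(\sigma))$ and all the angles $\angle_c(1,v')$ with $v'\in\sigma\setminus\{c\}$ are at least $L-C$.*

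*(b) Let $g\in G$ and $\dim\sigma\ge1$. If $(\partial_t^g-\partial_t)\sigma\ne0$, then $\angle_c(1,a(\sigma))\le C_g$ for all $c$.*

*Proof.* (a) Either $v=c$ or $\angle_c(g,v)>L_0$. This gives the first claim. So geodesics from $1$ to $g$ avoid $c$, and the lower bounds follow. They exclude $\sigma=\{c\}$, since $\angle_c(1,a(c))\le L_0$.

(b) Suppose some $\angle_c(1,a(\sigma))$ is large in terms of $g$. By Lemma 2.4(c), $\rho(g,v)-\rho(1,v)=\rho(g,c)-\rho(1,c)$ for every $v\in\sigma$. Hence $\partial_t^g\sigma=\partial_t\sigma$. ∎

## 3. Schur multipliers and equality questions

Let $\Omega\subset G^{m+1}$. The *Schur norm* $\|f\|_S$ of $f\colon\Omega\to\mathbb C$ is the least $\lambda$ such that $f$ is a pointwise limit of convex combinations of functions
$$\lambda f_0(x_0)\cdots f_m(x_m),\qquad|f_j|\le1.$$
It is a Banach algebra norm. It dominates the supremum norm and does not increase under restriction.

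Let $A^+$ be the unitization of $A$. The reduced norm of a finite sum $b=\sum b_gg$, with $b_g\in A^+$, is the norm of the $G\times G$ matrix $b(x,x')=x\cdot b_{x^{-1}x'}$. Suppose $\Omega$ contains all tuples with $x_{j-1}^{-1}x_j\in\operatorname{supp}b_j$ for every $j$. Then
$$\Big\|\Big(\sum_{x_1,\dots,x_{m-1}}f(x_0,\dots,x_m)\,b_1(x_0,x_1)\cdots b_m(x_{m-1},x_m)\Big)_{x_0,x_m}\Big\|\le\|f\|_S\prod_j\|b_j\|.\tag{3.1}$$
Indeed, for a product function this matrix is $f_0b_1f_1\cdots b_mf_m$. The general case follows by convexity and entrywise limits.

A *question* asks whether $\alpha(x_i)=\beta(x_j)$, where $\alpha,\beta$ are arbitrary maps from $G$ to a countable set. The indicator of the answer "yes" has Schur norm at most one. It is the expectation of $\xi_{\alpha(x_i)}\xi_{\beta(x_j)}$ for independent random signs $\xi$.

Asking $q$ questions, each chosen according to the earlier answers, divides $\Omega$ into at most $2^q$ *pieces*. The indicator of each piece has Schur norm at most $2^q$. Therefore
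$$\|f\|_S\le4^q\max_{\text{pieces }\Omega'}\|f|_{\Omega'}\|_S.\tag{3.2}$$

An object depending on $(x_0,\dots,x_m)$ is *held by $j$* on a piece if it is a function of $x_j$ alone there. It is *held* if it is held by some $j$, and *public* if it is constant on the piece. A held object with $N$ possible values can be made public with $\lceil\log_2N\rceil$ questions. Two held sets of bounded size can be compared element by element with $O(1)$ questions.

Assertions made "after" some questions are asserted on every resulting piece. The symbols $O$ and $o$ refer to a parameter $r\to\infty$. They are uniform in $\Omega$ and in the held vertices, given the implied constants in the hypotheses.

**Lemma 3.1.** *Let $y,y'$ be vertices held by $i,j$ respectively, with $d(y,y')=O(r)$. After $O(\log r)$ questions:*

* *there is $w\in I(y,y')$ held by both $i$ and $j$, and $d(y,y')$ and $d(y,w)$ are public;*
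* *every slice $I_n(y,y')$ is the union of a set held by $i$ and a set held by $j$;*
* *the slice is held by $i$ for $n\le d(y,w)-C$, and by $j$ for $n\ge d(y,w)+C$.*

*Proof.* Fix a geodesic $[1,v]$ for every vertex $v$, and put $E(v)=N_{\nu+1}([1,v])$. Call $d(1,\cdot)$ the height, and put $p=(y|y')_1$.

The set $E(y)\cap E(y')$ has no vertex of height greater than $p+C$. By Lemma 2.2(a), it has a vertex of height within $C$ of $n$ whenever $0\le n\le p$. By the same lemma, each edge of a geodesic from $y$ to $y'$ lies in $E(y)$ or in $E(y')$. So every such geodesic meets $E(y)\cap E(y')$. A meeting point is near all three sides of the triangle, so its height is $p+O(1)$.

Let $R=O(r)$ be an integer bounding $d(y,y')$. Make the heights of $y$ and $y'$ public modulo $2R+1$. Their difference is then public, so $d(1,y)$ is held by both $i$ and $j$.

For a public integer $k$, put $n=d(1,y)-k$. With $O(1)$ questions we can test the statement "$n<0$, or $E(y)\cap E(y')$ has a vertex of height within $C$ of $n$". It is true for $n\le p$ and false for $n>p+2C$. Since $0\le d(1,y)-p\le R$, binary search finds an integer $n=p+O(1)$ held by both.

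Let $Z$ be the set of vertices of $E(y)\cap E(y')$ with height within a large constant of $n$. It has bounded size and diameter, and it meets every geodesic from $y$ to $y'$. After $O(1)$ further questions it is held by both $i$ and $j$. Make $d(y,b)$ and $d(b,y')$ public for all $b\in Z$. Then $d(y,y')$ is the minimum of their sums, and $I(y,y')$ is the union of the sets $I(y,b)\cup I(b,y')$ over the minimizing $b$. Take $w$ to be a minimizer. ∎

**Lemma 3.2.** *Let $z,y,y'$ be held vertices at mutual distance $O(r)$. After $O(\log r)$ questions, $\omega_z(y)$ is a combination of boundedly many held vertices, with coefficients of Schur norm $O(1)$. The same is true of $\omega_z(y)-\omega_z(y')$, with coefficients of Schur norm $O(e^{-\varepsilon p})$, where $p=(y|y')_z$ is public.*

*Proof.* Let $z,y$ be held by $i,j$. Apply Lemma 3.1 to them, obtaining $w$. We divide the levels of the walk into three ranges.

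At levels below $d(z,w)-C$, the state spaces and transition matrices are held by $i$, since $z$ and the slices are.

Put $n_0=d(z,w)+C+1$. If $n_0\le d(z,y)$, the set
$$Z=N_\nu(I_{n_0-1}(z,y)\cup I_{n_0}(z,y))$$
is held by $j$. Use Lemma 3.1 to make $d(z,b)$ public for all $b\in Z$. If $(v|y)_z\ge n_0$, then $I_{n_0}(z,v)\subset Z$ by Lemma 2.2(b). For such $v$,
$$d(z,v)=\min_{b\in Z}\big(d(z,b)+d(b,v)\big),$$
and the slices $I_n(z,v)$ with $n\ge n_0$ are determined by the intervals $I(b,v)$ for the minimizing $b$. This applies to every $v\in N_{2\nu}(I_{n-1}(z,y)\cup I_n(z,y))$ with $n\ge n_0+C$. So, from a bounded distance above $n_0$ onwards, the state spaces and transition matrices are held by $j$.

Boundedly many transitions remain. They involve boundedly many candidate vertices $v$, all of which are held. Applying Lemma 3.1 to the pairs $(z,v)$ and comparing vertices makes these transition matrices public. The initial distribution is made public in the same way.

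Thus any product of consecutive transition matrices is a product of at most three held stochastic matrices of bounded size. This proves the first claim, and its analogue for the law of the walk at any one level.

Do the same for $y'$, and make $p$ public. We may assume $p\ge2D$. Put $k=\lfloor p/D\rfloor-1$. As in Lemma 2.3(a), the laws $\lambda,\lambda'$ of the two walks at level $kD$ are both supported in $S_{kD}^+(z,y)$. After $O(1)$ questions to match their states,
$$\omega_z(y)-\omega_z(y')=(\lambda-\lambda')M_1M_2M_3,$$
where the held matrices $M_1,M_2,M_3$ together comprise $k-1$ transitions. In each of them, subtract the first row from every row. This does not change the product, because $\lambda-\lambda'$ has total mass zero. A held function has Schur norm equal to its supremum norm, so (2.3) gives the bound. ∎

**Lemma 3.3.** *Let $x,v$ be held vertices with $d(x,v)=O(r)$.*

*(a) After $o(r)$ questions, $\rho(x,v)$ is a public constant plus a function of Schur norm $o(r)$.*

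*(b) Suppose $d(x,v)\ge r-O(1)$, and $x',v'$ are held vertices at bounded distance from $x,v$ respectively. Then (2.4) has Schur norm at most $e^{-\varepsilon r+o(r)}$.*

*Proof.* Fix $n$. By Lemmas 2.4(a) and 3.1, $O(\log r)$ questions produce a bounded list of distinct held elements $z$ with $d(x,z)=n$, including all those that contribute to the sums under consideration. By Lemma 3.1, a further $O(\log r)$ questions make $\Phi_z$ public on the held vertices supplied by Lemma 3.2.

For (b), Lemma 3.2 now bounds each term of (2.4) at this distance by $O(e^{-\varepsilon r})$ on each piece. By (3.2), their sum has Schur norm at most $r^{O(1)}e^{-\varepsilon r}$. Add over the $O(r)$ values of $n$.

For (a), apply Lemma 3.1 to $x,v$, obtaining $w$. First consider the $z$ with $d(x,z)\le d(x,w)-\sqrt r$. They satisfy $(v|w)_z\ge\sqrt r$. By the argument for (b), the sum of $\varphi_z(x,v)-\varphi_z(x,w)$ over these $z$ has Schur norm at most $r^{O(1)}e^{-\varepsilon\sqrt r}$. The sum of $\varphi_z(x,w)$ over the same $z$ is $O(r)$, and it is held, because $x$ and $w$ are held by the same index. Make its integer part public.

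Treat the disjoint set of $z$ with $d(v,z)\le d(v,w)-\sqrt r$ symmetrically. There remain $O(\sqrt r)$ contributing elements $z$. After $O(\sqrt r\log r)$ questions, each of their terms has Schur norm $O(1)$. ∎

## 4. Deforming a K-theory class

Put $B=A\rtimes_rG$ and $\mathcal A=\mathbb C1+C_c(G,A)\subset B^+$. Let $u=1+\sum u_gg\in\mathcal A$ be invertible in $B^+$. Choose $u_0\in1+C_c(G,A)$ with $\|1-uu_0\|\le1/4$ and $\|1-u_0u\|\le1/4$. For $r\ge1$ put
$$u_r=u_0\sum_{j=0}^{r-1}(1-uu_0)^j.$$
These elements are bounded in norm and supported in word balls of radius $O(r)$. Both $1-uu_r$ and $1-u_ru$ have norm at most $4^{-r}$.

We work with column-finite $\mathcal S\times\mathcal S$ matrices over $\mathcal A$. Operators on $V$ are such matrices, with scalar entries. For $b=\lambda+\sum b_gg\in\mathcal A$ put
$$\pi(b)=\lambda+\sum_g\pi(g)\otimes b_gg.$$
Let $\pi'(b)$ agree with $\pi(b)$ in degrees $\ge0$ and equal $\lambda$ in degree $-1$. Both $\pi$ and $\pi'$ are unital homomorphisms.

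Let $Q_k$ be the projection onto degree $k$. Let $\chi$ be the projection onto the simplices of positive dimension at $d$-distance greater than $r$ from $1$. Put
$$E_g=(\partial_t^g-\partial_t)\chi^g,\qquad E=[\pi(u),\partial_t]\chi=\sum_gE_g\,\pi(u_gg).$$

Fix $t_1\ge0$. We consider families of matrices indexed by $r\in\mathbb N$ and $t\in[0,t_1]$. The following families are called *letters*:

* $Q_k$, $\partial_t$, $h_t$ and $E$;
* $\pi(b_r)$, where $(b_r)$ is any bounded sequence in $\mathcal A$ supported in word balls of radius $O(r)$.

The *error letters* are $E$ and those $\pi(b_r)$ with $\|b_r\|\le4^{-r}$. We regard $\emptyset$ as having distance zero from every vertex.

**Proposition 4.1.** *Fix a product of letters containing $k$ error letters. Its entries in the columns at distance $O(r)$ from $1$ have norm at most $e^{-\varepsilon kr+o(r)}$, uniformly in the entry and in $t\in[0,t_1]$.*

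The term $o(r)$ depends on the product, but $\varepsilon$ does not.

*Proof.* After expanding $E$, we may consider a product $M_0\pi(b_1)M_1\cdots\pi(b_m)M_m$, where each $M_j$ is a product of operators $Q_i,\partial_t,h_t,E_g$. Its $(\tau,\sigma)$ entry is an element of $\mathcal A$. The $G\times G$ matrix of that element is the matrix in (3.1), with
$$f(x_0,\dots,x_m)=\big\langle\pi(x_0)\tau,\ M_0^{x_0}M_1^{x_1}\cdots M_m^{x_m}\pi(x_m)\sigma\big\rangle.$$
We take $\Omega$ to be the set of tuples with $\ell(x_{j-1},x_j)\le Cr$ for all $j$.

Say that a function $\Omega\to V$ has *size at most $\lambda$* if it is a finite sum $\sum f_\alpha\sigma_\alpha$ with $\sum\|f_\alpha\|_S\le\lambda$. Here each $\sigma_\alpha$ must be a held oriented simplex, at distance $O(r)$ from $x_0$ wherever $f_\alpha\ne0$. The function $\pi(x_m)\sigma$ has size at most one.

Let $x$ be one of the $x_j$. We claim that applying $Q_i$, $\partial_t^x$ or $h_t^x$ multiplies the size by at most $e^{o(r)}$, and that applying $E_g^x$ multiplies it by at most $e^{-\varepsilon r+o(r)}$. It suffices to apply these operators to one held simplex $\sigma'$. The case of $Q_i$ is trivial.

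The faces of $\sigma'$ are held. For $h^x\sigma'$, treat each of the $O(r)$ terms of (2.5) separately. By Lemmas 3.1 and 2.2(c), after $O(\log r)$ questions its slices are translates of public subsets of $N_C(1)$ by one held element of $G$. Since $\Pi$ is equivariant, the term is then a combination of boundedly many held simplices, with bounded public coefficients.

Passing to $\partial_t^x$ or $h_t^x$ multiplies each resulting simplex $\tau'$ by $e^{t\beta(x)}$, where
$$\beta(x)=\rho(x,\tau')-\rho(x,\sigma').$$
By Lemma 2.4, $\beta(x)\le C$ pointwise. By Lemma 3.3(a), after $o(r)$ questions $\beta(x)$ is a constant plus a function of Schur norm $o(r)$. The constant is then at most $o(r)$. So $\|e^{t\beta(x)}\|_S\le e^{o(r)}$ on each piece, and (3.2) proves the claim for these operators.

For $E_g^x$, first make $d(xg,\sigma')$ public. The result is zero unless this distance exceeds $r$ and $\dim\sigma'\ge1$. In that case the coefficient of a face is
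$$\pm e^{t\beta(x)}\big(e^{t(\beta(xg)-\beta(x))}-1\big).$$
The function $\beta(xg)-\beta(x)$ is a mean of double differences. So Lemma 3.3(b) completes the proof of the claim.

Pairing a held oriented simplex with $\pi(x_0)\tau$ gives a difference of two equality indicators. Hence $\|f\|_S\le e^{-\varepsilon k'r+o(r)}$, where $k'$ is the number of factors $E_g$. The other error letters each contribute at most $4^{-r}\le e^{-\varepsilon r}$ in (3.1). ∎

Let $\mathcal R$ be the algebra of families generated by the letters. Let $\mathcal N$ be the ideal generated by the error letters.

Let $\mathcal J\subset\mathcal R$ consist of the families whose nonzero rows lie in sets $R_r\subset\mathcal S$ that are independent of $t$, have cardinality $e^{O(r)}$, and lie within distance $O(r)$ of $1$. This is a two-sided ideal. Indeed, right multiplication creates no new rows. For left multiplication, a column of a letter at distance $O(r)$ has at most $e^{O(r)}$ nonzero entries, all at distance $O(r)$.

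**Lemma 4.2.** *Let $W\in\mathcal R$ be invertible modulo $\mathcal N$, and suppose $W\equiv1+K$ modulo $\mathcal N$ with $K\in\mathcal J$. For large $r$, the compression of $1+K$ to $R_r$ is invertible over $B^+$ for all $t\in[0,t_1]$. Its class $\operatorname{cl}(W)\in K_1(B)$ is independent of $t$. For large $r$, it is also independent of $K$ and additive under products.*

*Proof.* Compression to a set $R$ is multiplicative on matrices whose nonzero rows lie in $R$. Enlarging $R$ changes the compression of $1+K$ to a block triangular matrix with an extra identity block. So the choice of $R_r$ is irrelevant.

Let $Z\in\mathcal J\cap\mathcal N$, with $|R_r|\le e^{Cr}$. Fix an integer $k>C/\varepsilon$. The family $Z^k$ is a fixed linear combination of products of letters, each containing at least $k$ error letters. Proposition 4.1 gives
$$\|(Z|_{R_r})^k\|\le e^{Cr-\varepsilon kr+o(r)}\longrightarrow0.$$
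So the spectral radius of $Z|_{R_r}$ tends to zero, uniformly in $t$.

Let $W'$ be an inverse of $W$ modulo $\mathcal N$, and put $K'=-W'K\in\mathcal J$. Both products of $1+K$ and $1+K'$ lie in $1+\mathcal J\cap\mathcal N$. This proves invertibility. The entries are continuous in $t$, so the class does not depend on $t$. The same estimate holds uniformly along the segment between two choices of $K$. Additivity follows from multiplicativity of compression. ∎

We now write down a formula for the transfer. Put $\eta=h_t\partial_th_t$ and $F=\partial_t+\eta$. Then
$$\eta^2=0,\qquad\partial_t\eta+\eta\partial_t=1,\qquad F^2=1.$$
For degree-preserving $U,U'$, put
$$\Theta=1+\partial_t\eta U\eta U'\partial_t,\qquad W(U,U')=\big(F\Theta^{-1}UFU'\Theta\big)_{\rm ev}.\tag{4.1}$$
Here $\Theta^{-1}=2-\Theta$. The subscript means that we keep the operator in even degrees and replace it by the identity in odd degrees.

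If $U'=U^{-1}$, then $W(U,U')$ is invertible. If, in addition, $U$ commutes with $\partial_t$, then
$$UFU'=\Theta F\Theta^{-1},\qquad\text{and hence}\qquad W(U,U')=1.\tag{4.2}$$
To see this, note that $\eta'=U\eta U^{-1}$ is another contraction of square zero, and that $\Theta=\partial_t\eta+\eta'\partial_t$. Therefore $\Theta\partial_t=\partial_t=\partial_t\Theta$ and $\Theta\eta=\eta'\partial_t\eta=\eta'\Theta$. These are formal identities, so they also apply in quotient rings.

From now on $U=\pi'(u)$, $U'=\pi'(u_r)$ and $W=W(U,U')$.

**Proposition 4.3.** *Lemma 4.2 applies to $W$, and $\operatorname{cl}(W)=-[u]$ for large $r$.*

*Proof.* The families $U,U'$ are mutually inverse modulo $\mathcal N$. We claim that $J=[U,\partial_t]-E$ lies in $\mathcal J$. Its columns of degree $\le0$ take values in degree $-1$. In positive degrees it equals
$$\sum_g(\partial_t^g-\partial_t)(1-\chi^g)\pi(u_gg).$$
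By Lemma 2.5(b) and (2.1), a nonzero column $\sigma$ of positive degree in $(\partial_t^g-\partial_t)(1-\chi^g)$ satisfies $\ell(1,a(\sigma))=O(r)$. There are at most $e^{O(r)}$ such simplices, which proves the claim. By (4.2), $W\in1+\mathcal J+\mathcal N$.

We compute the class at $t=0$, working modulo $\mathcal N$. Here $\pi(u)$ commutes with $\partial$. Let $\widetilde\Theta$ be the operator in (4.1) for the pair $\pi(u),\pi(u_r)$. We have $U=M\pi(u)$, where $M=1+(u_r-1)Q_{-1}$.

The operators $\Theta,\widetilde\Theta$ preserve degrees and are the identity in degree $-1$, so they commute with $M$. They agree modulo $\mathcal J$, and each has the form $1+\partial(\cdots)\partial$. Hence $\Theta^{-1}\widetilde\Theta=1+Z$, with $Z\in\mathcal J$ and $Z^2=0$. Applying (4.2) to $\pi(u)$ gives
$$W=(FMF)_{\rm ev}\,(1+FZF)_{\rm ev}\,(1-Z)_{\rm ev}\,(M^{-1})_{\rm ev}.$$
The two middle factors are unipotent, and the last is $1$. The first is $1+(u_r-1)FQ_{-1}F$, where $FQ_{-1}F$ is a scalar idempotent of rank one. So $\operatorname{cl}(W)=[u_r]=-[u]$. ∎

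## 5. The end of the deformation

Even for large $t$, the operators $\partial_t$ and $h_t$ need not be bounded on $\mathcal H=\ell^2(\mathcal S)$, because cone vertices have infinite valence. We correct this by a conjugation in degree zero.

Fix $\kappa$ with $\sum_ge^{-\kappa\ell(1,g)}<\infty$. Call a scalar matrix $M$ *local with constant $\lambda$* if
$$|M(\tau,\sigma)|\le\lambda e^{-\kappa\ell(a(\tau),a(\sigma))}.$$
By the Schur test, $\|M\|\le C\lambda$, and $M$ is the norm limit of its truncations to $\ell(a(\tau),a(\sigma))\le R$. In particular, $M$ is compact if $\sup_\sigma|M(\tau,\sigma)|\to0$ as $\tau\to\infty$.

For $x\in G$ and $v\ne c$ put
$$\psi_c(x,v)=\omega_c(x)\{y:\angle_c(y,v)>L_1+3L_0\},$$
and put $\psi_c(x,c)=0$. For $v\ne c$, this depends on $v$ only through $\operatorname{pr}_c(v)$. By Lemma 2.3(b), $\angle_c(x,y)\le L_0$ on the support of $\omega_c(x)$. Hence
$$\psi_c(x,v)>0\ \Rightarrow\ \angle_c(x,v)>L_1+2L_0,\qquad\angle_c(x,v)>L_1+4L_0\ \Rightarrow\ \psi_c(x,v)=1.\tag{5.1}$$

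For fixed $g\in G$ we also have
$$\sup_v|\psi_c(g,v)-\psi_c(1,v)|\to0\quad\text{as $c$ leaves finite sets}.\tag{5.2}$$
If $d(1,c)\to\infty$, this follows from Lemma 2.3(a). If $d(1,c)$ stays bounded, (2.1) gives cone vertices $c'$ with $\angle_{c'}(1,c)\to\infty$. By Lemma 2.3(c), the law of $\operatorname{pr}_c(y)$ is then eventually the same under $\omega_c(1)$, $\omega_c(g)$ and $\omega_c(c')$.

Let $T$ be the identity in degrees other than zero, and put
$$Tv=v+\sum_c\psi_c(1,v)\,c\qquad(v\in X).$$
Fix $v$. The cone vertices $c_1,\dots,c_k$ with $p_i=\psi_{c_i}(1,v)>0$ separate $1$ from $v$. List them by distance from $1$. If $c\in I(1,c_j)\setminus\{c_j\}$, then $c_j$ separates $c$ from $v$, so $\psi_c(1,c_j)=\psi_c(1,v)$. Thus $Tc_j=c_j+\sum_{i<j}p_ic_i$. It follows that $T$ is invertible, with
$$T^{-1}v=v-\sum_ip_i\prod_{j>i}(1-p_j)\,c_i.$$
In particular $\|T^{-1}v\|_1\le2$, and
$$\text{if $\angle_c(1,v)$ is large, then $T^{-1}v$ has total mass zero and is supported in }I(c,v).\tag{5.3}$$

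For a matrix $M$, write $\widehat M=T_tMT_t^{-1}$.

**Lemma 5.1.** *For large $t$, the matrices $\widehat\partial_t$ and $\widehat h_t$ are local.*

*Proof.* These matrices are $(T\partial T^{-1})_t$ and $(ThT^{-1})_t$. The unweighted matrices $T\partial T^{-1}$ and $ThT^{-1}$ have bounded entries. For each nonzero entry $(\tau,\sigma)$, we show that either $\ell(a(\tau),a(\sigma))\le C$, or there are $v\in\sigma$ and $g\in G\cap I(1,v)$ such that
$$\ell(g,a(\tau))\le C\quad\text{and}\quad\angle_{c'}(g,a(\sigma))\le C\ \text{ for all }c'.$$
In the second case, (2.1) gives $\ell(a(\tau),a(\sigma))\le C+Cd(g,a(\sigma))$. Lemma 2.4 gives $\rho(1,\tau)-\rho(1,\sigma)\le C-d(g,a(\sigma))/2$. So this dichotomy proves the lemma.

The first alternative covers $\partial$ in degrees $\ge2$, the rows of $T\partial$ indexed by $G$, and the column $\emptyset$. In each of the four remaining cases we specify $g$ and suppose that some $\angle_{c'}(g,a(\sigma))$ is large. Using Lemma 2.5(a), we show that the contribution then vanishes.

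*Row $c$ of $T\partial$, on an edge $\sigma=\{v,v'\}$.* The entry is $\pm(T(c,v)-T(c,v'))$. We may assume $T(c,v)\ne0$, so $c\in I(1,v)$. Take $g=a(c)$. If $c'=c$, both matrix coefficients equal $1$. Otherwise $c'$ comes after $c$ on a geodesic from $1$ to $v$. Then $\operatorname{pr}_c(v)=\operatorname{pr}_c(c')=\operatorname{pr}_c(v')$, and the coefficients again agree.

*The entry of $\partial T^{-1}$ on a vertex $v$.* Take $g=1$. The entry is the total mass of $T^{-1}v$, which is zero by (5.3).

*The $n$-th term of $h\sigma$, with $\dim\sigma\ge1$.* Take $g$ as in the paragraph after (2.5). Then $d(1,c')\ge n$. So $s_{n-1}v=s_{n-1}c'$ and $s_nv=s_nc'$ for every $v\in\sigma$. Every wedge in the term has a repeated factor.

*The $n$-th term of $hT^{-1}v$.* We may assume $n\le d(1,v)$. Take $g\in G$ in $I_{n-1}(1,v)\cup I_n(1,v)$. Again $d(1,c')\ge n$. By (5.3), all vertices in the support of $T^{-1}v$ have the same slices as $c'$ at levels $n-1$ and $n$, and their coefficients add up to zero. ∎

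**Lemma 5.2.** *Fix $g\in G$.*

*(a) For large $t$, the matrix $T_t^gT_t^{-1}-1$ is compact. Its norm tends to zero as $t\to\infty$.*

*(b) For fixed large $t$, we have $\|T_tE_g\|\to0$ as $r\to\infty$.*

*Proof.* (a) The matrix equals $(T_t^g-T_t)T_t^{-1}$. By (5.1) and Lemma 2.4(c), its entries are
$$(c,v)\longmapsto\sum_{w\ne c}\big(\psi_c(g,w)-\psi_c(1,w)\big)\,T^{-1}(w,v)\,e^{-t\lambda(w)},\tag{5.4}$$
where $\lambda(v)=\rho(c,v)$, and $\lambda(w)=\rho(c,w)+\rho(w,v)$ for $w\ne v$. Each $\lambda(w)$ is at least $\frac12\max(1,d(c,v))$. We show that a nonzero entry satisfies
$$\ell(a(c),a(v))\le C_g\max(1,d(c,v)).$$
The matrix is then local with constant $2e^{-t/4}$ for large $t$, and compact by (5.2).

Suppose (5.4) is nonzero. If $c\in I(1,v)$, put $g'=a(c)$. Otherwise some $w\in I(1,v)$ has $\psi_c(g,w)>0$ and $\angle_c(1,w)\le L_0$. Then $c\in I(1,g)$, and we put $g'=1$. In both cases $g'\in G\cap I(1,v)$ and $\ell(g',a(c))\le C_g$. By (2.1), it suffices to bound all the angles $\angle_{c'}(g',a(v))$.

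Suppose one of them is large in terms of $g$. By Lemma 2.5(a), statement (5.3) applies to $c'$. If $c'=c$, then $\psi_c(g,w)=\psi_c(1,w)=1$ for all $w$ occurring in (5.4), so the sum is zero.

If $c'\ne c$, then $\angle_{c'}(c,v)$ is large. So $\operatorname{pr}_c(w)=\operatorname{pr}_c(c')$ for every $w$ in the support of $T^{-1}v$. Also $\lambda(w)=\rho(c,v)$ for all these $w$, by Lemma 2.4(c). Here, for $w\ne c',v$, we use that $c'$ lies in both $I(1,w)$ and $I(c,w)$, which gives
$$\angle_w(c,v)\ge\angle_w(1,v)-2L_0>L_1.$$
Thus (5.4) is a multiple of the total mass of $T^{-1}v$, and is again zero. Both cases contradict our assumption.

(b) By Lemma 2.4(b) and (d), the entries of $E_g$ tend to zero uniformly. Let $\sigma$ be a nonzero column. The nonzero entries of $T_tE_g\sigma$ lie at faces of $\sigma$ other than cone vertices, or at cone vertices $c\in I(1,v)$ with $v\in\sigma$.

In the first case the anchors are at bounded distance. In the second, both parts of Lemma 2.5 together give $\angle_{c'}(a(c),a(\sigma))\le C_g$ for all $c'$. So $\ell(a(c),a(\sigma))\le C_g(1+d(c,v))$. Since $|T_t(c,v)|\le e^{-td(c,v)/2}$, the matrix $T_tE_g$ is local, with a constant that tends to zero. ∎

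Put $\mathcal L=\mathbb B(\mathcal H)\otimes B^+$ and $\mathcal K=\mathbb K(\mathcal H)\otimes B^+$, so that $K_1(\mathcal K)=K_1(B)$. By Fell absorption, $\pi'$ extends to a $*$-homomorphism $B^+\to\mathcal L$. Write $\mathsf W(M)$ for the expression $W(M,M^{-1})$ of (4.1), formed using $\widehat\partial_t,\widehat h_t$ in place of $\partial_t,h_t$.

**Proposition 5.3.** *For $t$ sufficiently large, depending on $u$, the operator $\widehat\partial_t$ commutes with $\pi(G)$ modulo compact operators. Moreover $\mathsf W(\pi'(u))\in1+\mathcal K$ has class $-[u]$.*

*Proof.* Take $t$ so large that Lemma 5.1 holds and Lemma 5.2 applies to a finite symmetric set containing $\Sigma$ and the supports of $u$ and $u_0$. For $g$ in this set,
$$\widehat{\pi(g)}-\pi(g)=\pi(g)\big(T_t^{g^{-1}}T_t^{-1}-1\big)$$
is compact. As in Proposition 4.3, the bounded operator $[\widehat{\pi(g)},\widehat\partial_t]-T_tE_g\pi(g)$ has finitely many nonzero rows. Letting $r\to\infty$ shows that $[\widehat{\pi(g)},\widehat\partial_t]$ is compact. So $[\pi(g),\widehat\partial_t]$ is compact for the generators, and hence for all $g\in G$.

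By Lemma 5.2(a), we can also arrange the following. The segment from $U$ to $\widehat U$ consists of invertible elements, and both products of $\widehat U$ and $\widehat{\pi'(u_0)}$ are within $1/2$ of $1$. Fix such a $t$, and take $t_1=t$ in §4. As $r\to\infty$, we have $\widehat{U'}\to\widehat U^{-1}$ by the Neumann series, and $\widehat E\to0$ by Lemma 5.2(b).

By the formal identity (4.2), $W-1$ is a fixed linear combination of products of the following kind. Each has one distinguished factor, equal to $UU'-1$, $U'U-1$ or $[U,\partial_t]$. Its other factors are among $\partial_t,\eta,U,U',Q_k$. Define $K$ by replacing the first two distinguished factors by $0$ and the third by $J$.

Then $K\in\mathcal J$ and $W\equiv1+K$ modulo $\mathcal N$. The convergences above show that
$$1+\widehat K\longrightarrow\mathsf W(\widehat U)\quad\text{in }\mathcal L.$$
Each $\widehat K$ has finitely many nonzero rows, so it lies in $\mathcal K$.

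Choose a finite set $R\supset R_r$ whose span is invariant under $T$. By block triangularity, $1+\widehat K$ has the same class as its compression to $R$. That compression is conjugate to the compression of $1+K$. So $[\mathsf W(\widehat U)]=-[u]$ by Proposition 4.3.

Finally, $\widehat U-U\in\mathcal K$. By (4.2), $\mathsf W$ therefore maps the segment from $\widehat U$ to $U$ to a path of invertible elements of $1+\mathcal K$. ∎

## 6. The boundary

Bowditch [Bo, §8] makes $X\cup\partial\Gamma$ a compact metrizable $G$-space. The points of $G$ are isolated, and their complement $\Delta=\mathcal C\cup\partial\Gamma$ is the Bowditch boundary. Vertices $y_n\ne c$ converge to $c$ exactly when $\angle_c(1,y_n)\to\infty$. Convergence to a point of $\partial\Gamma$ is the usual Gromov convergence. Consequently, if $y_n$ and $y_n'$ are adjacent and both sequences leave every finite set, they have the same limits.

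Let $\mathcal S'$ be the set of nonempty simplices other than cone vertices, and put $Y=\mathcal S'\sqcup\Delta$. Topologize $Y$ so that the points of $\mathcal S'$ are isolated and $\sigma_n\to\xi\in\Delta$ exactly when $a(\sigma_n)\to\xi$. On $\mathcal S'$, the map $a$ is finite-to-one and equivariant up to bounded word distance. So $Y$ is a compact metrizable $G$-space, and it contains $\mathcal S\setminus\{\emptyset\}$.

Let $f\in C(Y)$ act on $\mathcal H$ by multiplication, with $f(\emptyset)=0$. Then $f(\sigma)-f(a(\sigma))\to0$ as $\sigma$ leaves finite sets. Also $f(g)-f(g')\to0$ when $g\to\infty$ and $\ell(g,g')$ is bounded. Hence
$$C(Y)\text{ commutes with every local matrix modulo compact operators.}\tag{6.1}$$

Put $\mathfrak B=(A\otimes C(Y))\rtimes_rG$.

**Proposition 6.1.** *Under the hypothesis of Theorem C, $K_1(\mathfrak B)=0$.*

*Proof.* **Step 1: almost equivariant maps.** Bartels [Ba, Theorem 3.1 and Remark 0.4] proved that there is an integer $n$ with the following property. For every finite $\Sigma'\subset G$ and every $\epsilon'>0$, there are a countable $G$-set $\Lambda$ with stabilizers in $\mathcal F$ and a continuous map $f\colon\Delta\to\operatorname{Prob}(\Lambda)\subset\ell^1(\Lambda)$ such that
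$$|\operatorname{supp}f(y)|\le n,\qquad\|f(gy)-gf(y)\|_1<\epsilon'\quad(g\in\Sigma').$$

The same holds for $Y$, with $n+1$ in place of $n$. To see this, first extend $f$ by assigning to each $\sigma\in\mathcal S'$ its value at a nearest point of $\Delta$. The extension is continuous, and it satisfies the inequality outside a finite subset of $\mathcal S'$. Choose a finitely supported $\beta\colon\mathcal S'\to[0,1]$, equal to $1$ on that subset, with $|\beta(g\sigma)-\beta(\sigma)|<\epsilon'$ for $g\in\Sigma'$. Replace $f(\sigma)$ by
$$\beta(\sigma)\delta_\sigma+(1-\beta(\sigma))f(\sigma)\in\operatorname{Prob}(\mathcal S'\sqcup\Lambda).$$
The error is now less than $3\epsilon'$. We may take $n$ to be even.

Given such an $f$ on $Y$, let $\theta_j(y)$ be the $j$-th largest weight of $f(y)$ minus the $(j+1)$-st. This defines a continuous map $\theta\colon Y\to\mathbb R^n$. Put $\gamma=1/(4n^2)$. Since $\sum_jj\theta_j=1$, we have $\max_j\theta_j\ge4\gamma$.

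Where $\theta_j>\gamma$, the set $\lambda_j(y)$ of the $j$ heaviest points is well defined and locally constant. For $g\in\Sigma'$ we have $|\theta_j(gy)-\theta_j(y)|\le2\epsilon'$. If $\epsilon'<\gamma/2$, then also $\lambda_j(gy)=g\lambda_j(y)$ whenever both sides are defined.

**Step 2: a subalgebra with zero K-theory.** For a nonempty set $I\subset\{1,\dots,n\}$, let $Y_I=\{y:\theta_j(y)>\gamma\text{ for all }j\in I\}$ and $\lambda_I=(\lambda_j)_{j\in I}$. Consider the open subgroupoid
$$\{(g,y):y,gy\in Y_I,\ \lambda_I(gy)=g\lambda_I(y)\}\subset G\ltimes Y.$$
Its reduced algebra with coefficients in $A$ is a subalgebra $\mathfrak B_I\subset\mathfrak B$. These subalgebras decrease as $I$ grows.

The map $\lambda_I$ takes values in the $G$-set $\Lambda_I$ of $I$-tuples of nonempty finite subsets of $\Lambda$. Its stabilizers lie in $\mathcal F$. Indeed, $\mathcal F$ is closed under finite-index overgroups in $G$, because an infinite subgroup fixes at most one cone vertex.

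Let $\mathcal O\subset Y\times\Lambda_I$ be the $G$-saturation of the graph of $\lambda_I$. Our subgroupoid is the restriction of $G\ltimes\mathcal O$ to this graph, which is open and meets every orbit. So $\mathfrak B_I$ is Morita equivalent to $(A\otimes C_0(\mathcal O))\rtimes_rG$. By Green's imprimitivity theorem, it is Morita equivalent to a direct sum of algebras $(A\otimes C_0(O))\rtimes_rH$ with $H\in\mathcal F$. Thus $\mathfrak B_I$ has zero K-theory, also after tensoring with any separable commutative C\*-algebra.

For $z\in\mathbb R^n$ put $I(z)=\{j:z_j\ge2\gamma\}$. Let $O_*=\{z:\max_jz_j>2\gamma\}$, and define
$$\mathfrak D=\{b\in C_0(O_*,\mathfrak B):b(z)\in\mathfrak B_{I(z)}\text{ for all }z\}\subset C_0(\mathbb R^n,\mathfrak B).$$
The open sets $\{z:|I(z)|\le k\}$ give a finite filtration of $\mathfrak D$ by ideals. Its subquotients are
$$\bigoplus_{|I|=k}C_0(\{z\in O_*:I(z)=I\})\otimes\mathfrak B_I.$$
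The restriction maps are onto because a $\mathfrak B_I$-valued function can be extended within the open set $\{z\in O_*:I(z)\subset I\}$. Hence $K_*(\mathfrak D)=0$.

**Step 3: every class comes from such a subalgebra.** After replacing $A$ by a matrix algebra over $A$, represent a given class of $K_1(\mathfrak B)$ by an invertible $w\in1+C_c(G,A\otimes C(Y))$. Choose $w'$ of the same form, very close to $w^{-1}$.

Choose a Lipschitz projection-valued function $p\colon\mathbb R^n\to M_k(\mathbb C)$, equal to a constant $p_\infty$ outside the ball of radius $\gamma/4$, such that $[p]-[p_\infty]$ is the Bott generator. Let $\Sigma'$ be symmetric and contain the supports of $w,w'$ and their product set. Take $f$ as in Step 1, with $\epsilon'$ very small. Put $P(z)=p(z-\theta(\cdot))\in M_k(C(Y))$ and
$$\widetilde w(z)=1+(w-1)(P(z)-p_\infty)\big(1+(w'-1)p_\infty\big).$$
This element is within $\|ww'-1\|$ of
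$$\big(1+(w-1)P(z)\big)\big(1+(w'-1)p_\infty\big).$$

The projections $P(z)$ almost commute with $w$ and $w'$, uniformly in $z$. So $\widetilde w$ is invertible once $w'$ is close enough to $w^{-1}$ and $\epsilon'$ is small enough. This remains true with $s\theta$ in place of $\theta$, for $0\le s\le1$. Taking $s=0$ shows that $[\widetilde w]\in K_1(C_0(\mathbb R^n,\mathfrak B))$ is the Bott image of $[w]$.

The coefficient of $g$ in $\widetilde w(z)-1$ vanishes unless $g\in\Sigma'$. It is supported at points $y$ for which $\theta(y)$ and $\theta(g^{-1}y)$ are within $\gamma/2$ of $z$ in each coordinate. By Step 1, $\widetilde w-1\in M_k(\mathfrak D)$. By spectral permanence, $[\widetilde w]$ comes from $K_1(\mathfrak D)=0$. Bott periodicity gives $[w]=0$. ∎

## 7. Proofs of the main results

**Proof of Theorem C.** The statement is trivial for finite $G$, and finite peripheral subgroups can be discarded. So §§2–6 apply. The hypothesis is preserved by suspension and by passing to matrices over $A$. It therefore suffices to show that $[u]=0$ in $K_1(B)$ for every invertible $u\in1+C_c(G,A)$.

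Regard $B$ as a subalgebra of $\mathfrak B$. By Proposition 6.1, after passing to matrices again, there is a path $w_s$ of invertible elements of $1+\mathfrak B$ from $u$ to $1$. Choose $t$ as in Proposition 5.3. By Fell absorption,
$$(b\otimes f)g\longmapsto f\pi(g)\otimes bg\qquad(b\in A,\ f\in C(Y))$$
defines a unital $*$-homomorphism $\mathfrak B^+\to\mathcal L$ extending $\pi'$. We denote it by $\pi'$ as well.

Its image preserves degrees. By Proposition 5.3, Lemma 5.1 and (6.1), its image commutes with $\widehat\partial_t$ modulo $\mathcal K$. So, by (4.2), $\mathsf W(\pi'(w_s))$ is a path of invertible elements of $1+\mathcal K$. It starts at an element of class $-[u]$ and ends at $1$. Hence $[u]=0$. ∎

**Proof of Theorem A.** First let $G$ be finitely generated. By [HK], $\operatorname{Obs}_*$ vanishes with all coefficients for virtually cyclic groups, including finite groups. So we may discard the finite $P_i$. If none remain, apply Theorem C to $A\otimes\mathsf N$.

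Otherwise let $\mathsf M$ be the mapping cone of the equivariant inclusion $c_0(\mathcal C)\to\mathbb K(\ell^2\mathcal C)$. Minimal tensor products and reduced crossed products commute with mapping cones. So, for $H\le G$ and a separable $H$-C\*-algebra $A'$, the groups $\operatorname{Obs}_*(H,A'\otimes\mathsf M)$ vanish exactly when
$$\operatorname{Obs}_*(H,A'\otimes c_0(\mathcal C))\to\operatorname{Obs}_*(H,A'\otimes\mathbb K(\ell^2\mathcal C))\cong\operatorname{Obs}_*(H,A')$$
is bijective. By Green's imprimitivity theorem, this is the map induced by inclusions of stabilizers,
$$\bigoplus_{Hc\in H\backslash\mathcal C}\operatorname{Obs}_*(H_c,A')\to\operatorname{Obs}_*(H,A').\tag{7.1}$$

If $H$ is virtually cyclic, both sides of (7.1) vanish. If $H$ fixes a cone vertex, that summand maps by the identity. All other stabilizers are then finite, so the other summands vanish. Thus (7.1) is bijective for every $H\in\mathcal F$ and every $A'$.

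Theorem C therefore applies to $A\otimes\mathsf M\otimes\mathsf N$. It shows that (7.1) is bijective for $H=G$ and $A'=A$, as required.

Now let $G$ be countable. By [Os, Theorem 2.44], there are a finitely generated subgroup $G'$ and subgroups $P_i'\le G'\cap P_i$ with two properties: $G'$ is hyperbolic relative to the $P_i'$, and $G$ is obtained by amalgamating $G'$ with each $P_i$ along $P_i'$. Pimsner's theorem [Pi], applied to $A\otimes\mathsf N$, gives a long exact sequence
$$\cdots\to\bigoplus_i\operatorname{Obs}_*(P_i',A)\to\operatorname{Obs}_*(G',A)\oplus\bigoplus_i\operatorname{Obs}_*(P_i,A)\to\operatorname{Obs}_*(G,A)\to\cdots.$$
The component of the first map into $\operatorname{Obs}_*(G',A)$ is bijective by the finitely generated case. The theorem follows. ∎

**Proof of Corollary B.** Part 1 follows from Theorem A and (1.1). Part 2 follows from part 1 and the fact that the conjecture with coefficients passes to subgroups [CE].

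For part 3, the map $\mu_{H,A}$ is injective exactly when the connecting map $\operatorname{Obs}_*(H,A)\to K^{\rm top}_{*-1}(H,A)$ vanishes. By Theorem A, every class in $\operatorname{Obs}_*(G,A)$ is a sum of classes from the $P_i$. So, by naturality, the connecting map for $G$ vanishes if those for the $P_i$ do. The same argument applies after tensoring with $\mathbb Q$. ∎
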